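\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title{Spectral gap for the conservative dynamics of lattice Coulomb and Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
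\noindent We study the nearest neighbour Kawasaki dynamics of integer charges on a torus of side $L$. For the two-dimensional Coulomb gas we prove that the spectral gap is bounded below uniformly in $L$ at every temperature above the Berezinskii--Kosterlitz--Thouless temperature. For the interaction $(-\Delta)^{-\alpha}$, $0\le\alpha\le1$, in any dimension $d\ge2$ and at high temperature, we show that the gap has exact order $L^{-(2-2\alpha)}$. Long range forces therefore produce every dynamical exponent between $0$ and $2$, although charge is locally conserved and the jump rates are bounded.
\end{abstract}

\section{Introduction}

We prove that the planar lattice Coulomb gas, evolving by nearest neighbour jumps of unit charges, has a relaxation time bounded independently of the volume throughout its plasma phase (Theorem \ref{thm:main}). We also find the relaxation time of lattice Coulomb and Riesz gases at high temperature in all dimensions $d\ge2$ (Theorem \ref{thm:riesz}). The planar gas describes vortices in superfluid and superconducting films (\cite{KT}, \cite{AHNS}), and this dynamics is used to simulate them (\cite{WWJ}).

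For finite range interactions at high temperature, Kawasaki dynamics has relaxation time of order $L^2$ (\cite{LY}, \cite{CM}). The Bochner method of \cite{BCDP} assumes a summable potential. A plasma is expected to behave differently: by Ohm's law and Gauss' law, a charge inhomogeneity should decay at a rate which stays positive at long wavelengths. In the plane this is expected all the way to the Berezinskii--Kosterlitz--Thouless (BKT) transition, whose existence was proved in \cite{FS}.

The rigorous results on screening in the lattice gas are static. They go back to Brydges \cite{Br}, and D'Alimonte and Lammers \cite{DL} have obtained Debye screening in the whole planar plasma phase. Garban and Sep\'ulveda \cite{GS} showed that the planar gas can be sampled locally through the Villain model. For the one-component plasma in the continuum, Poincar\'e inequalities uniform in the number of particles were proved by Suzuki \cite{Su} and Chafa\"{\i} \cite{Ch} at the Ginibre temperature, and by Boursier and Lebl\'e \cite{BL} in their construction of a fluid phase. Those proofs use holomorphic functions. We know of no earlier bound of the correct order for the gap of the lattice gases considered here, at any temperature.

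We first reduce the problem to a Poincar\'e inequality for a compact spin system, which in the plane is the Villain model. That model has a monotone random cluster representation (\cite{Cha}, \cite{DF}, \cite{DL}). Monotonicity does not control boundary conditions which point in different directions, and the main step is to handle these up to the critical point. The Riesz gas is then written as a Coulomb gas in a random background.

\section{The system}

Let $d\ge2$, $L\ge3$ and $T=(\Z/L\Z)^d$. Let $B$ be the set of edges of $T$, oriented in the positive coordinate directions. Put $\nabla h(e)=h(y)-h(x)$ for $e=(x,y)$, and let $\nabla^*$ be the adjoint for the Euclidean scalar products. We regard $M=\nabla^*\nabla=-\Delta$ as an operator on functions with zero sum. Its spectrum lies in $[\lambda_L,4d]$, where $\lambda_L=4\sin^2(\pi/L)$ is the smallest eigenvalue.

The state space is $\Omega=\{q\in\Z^T:\sum_xq_x=0\}$. For $\beta>0$ and $\alpha\in[0,1]$ consider the probability measure
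\begin{equation}\label{eq:mu}
\mu_{\alpha,\beta}(q)\propto\exp\big(-2\pi^2\beta\langle q,M^{-\alpha}q\rangle\big).
\end{equation}
This is the lattice Coulomb gas if $\alpha=1$, and the Riesz gas with interaction of order $|x|^{-(d-2\alpha)}$ if $0<\alpha<1$.

The configuration $q^{\pm e}=q\pm\nabla^*1_e$ is obtained by moving one unit of charge along $e$. Given a strictly positive probability measure $\mu$ on $\Omega$, the Kawasaki dynamics has generator
\[
\mathcal Lf(q)=\sum_{e\in B}\sum_{\pm}\min\Big(1,\frac{\mu(q^{\pm e})}{\mu(q)}\Big)\big(f(q^{\pm e})-f(q)\big).
\]
Its Dirichlet form and spectral gap are
\[
\mathcal E_\mu(f)=\sum_{e\in B}\sum_{q\in\Omega}\min\big(\mu(q),\mu(q^{+e})\big)\big(f(q^{+e})-f(q)\big)^2,
\qquad
\gap(\mu)=\inf_f\frac{\mathcal E_\mu(f)}{\Var_\mu f}.
\]
Since $\mathcal L$ is bounded on $L^2(\mu)$, it is enough to consider bounded $f$.

\begin{remark}
The heat bath rates, and the rates $(\mu(q^{\pm e})/\mu(q))^{1/2}$, are at least half of the rates above. Our lower bounds on the gap apply to them as well.
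\end{remark}

Let $\T=\R/2\pi\Z$ and
\begin{equation}\label{eq:v}
v(s)=\sum_{k\in\Z}e^{-\beta(s+2\pi k)^2/2}\ \propto\ \sum_{k\in\Z}e^{-k^2/(2\beta)}e^{iks},\qquad s\in\T .
\end{equation}
The Villain model on a finite graph is the law of angles $\theta_x\in\T$ with density proportional to $\prod_{xy}v(\theta_x-\theta_y)$. Let $g_\beta(x)$ be the limit of $\E\cos(\theta_0-\theta_x)$ along boxes increasing to $\Z^2$, with free boundary conditions. By Ginibre's inequality (\cite{Gi}; see \cite{AHPS} for the Villain model), this correlation increases with the graph and with $\beta$.

\begin{definition}
The BKT point is
\[
\beta_{\rm BKT}=\sup\{\beta: g_\beta \text{ decays exponentially}\}.
\]
The plasma phase of the planar Coulomb gas is the interval $0<\beta<\beta_{\rm BKT}$.
\end{definition}

By \cite{FS}, $\beta_{\rm BKT}$ is finite. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $d$ and $\beta$. We write $D_u$ for the derivative in the direction $u$, and $\dist$ for the distance in the supremum norm.

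\section{Electric fields}

For $\varrho\in\R^T$ with zero sum, the Coulomb gas with background charge $\varrho$ is
\begin{equation}\label{eq:back}
\mu^\varrho_\beta(q)=\frac1{Z_\beta(\varrho)}\exp\Big(-\frac\beta2\big\langle2\pi q-\varrho,M^{-1}(2\pi q-\varrho)\big\rangle\Big).
\end{equation}
Thus $\mu^0_\beta=\mu_{1,\beta}$. Let $P$ be the set of plaquettes of $T$, each with a fixed orientation, and let $\curl:\R^P\to\R^B$ send a plaquette to the unit flow around it. For $A\in\R^B$ define a probability measure on $\T^P$ by
\[
\nu_A(d\theta)\propto\prod_{e\in B}v\big((\curl\theta)_e+A_e\big)\,d\theta .
\]
We consider the inequality
\begin{equation}\label{eq:P}
\Var_{\nu_A}F\le\kappa\int\sum_{x\in P}|\partial_{\theta_x}F|^2\,d\nu_A,\qquad F\in C^\infty(\T^P).
\end{equation}
The next proof uses the local representation of the Coulomb energy by an electric field, as in \cite{MR} and \cite{GS}.

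\begin{proposition}\label{prop:red}
Suppose that \eqref{eq:P} holds, with the same $\kappa$, for all $A$ such that $\nabla^*A=-\varrho$. Then $\gap(\mu_\beta^\varrho)\ge c(d,\beta,\kappa)>0$.
\end{proposition}

\begin{proof}
In this proof constants may also depend on $\kappa$.

\textbf{Step 1} (the field). Let $\mathcal Z=\ker\nabla^*$ and
\[
\Gamma_q=\{E\in\R^B:\nabla^*E=2\pi q-\varrho\},\qquad\Gamma=\bigcup_{q\in\Omega}\Gamma_q .
\]
Give each affine space $\Gamma_q$ its Lebesgue measure, and let $E\in\Gamma$ have density $\rho(E)\propto e^{-\beta|E|^2/2}$. On $\Gamma_q$, the number $|E|^2$ is the quadratic form in \eqref{eq:back} plus the squared norm of the projection of $E$ on $\mathcal Z$. Hence $q$ has law $\mu^\varrho_\beta$.

Fix $A^0\in\Gamma_0$. Every $q\in\Omega$ is the image under $\nabla^*$ of an integer flow, so $\Gamma=A^0+\mathcal Z+2\pi\Z^B$. Therefore $a=E\bmod2\pi$ lies in $A^0+K$, where the torus $K$ is the image of $\mathcal Z$ in $\T^B$. Its density with respect to Haar measure is proportional to $e^{W(a)}$, where $W(a)=\sum_e\log v(a_e)$. Given $a$, the variables $E_e$ are independent discrete Gaussians on $a_e+2\pi\Z$.

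\textbf{Step 2} (Poincar\'e inequality for $a$). For smooth $F$ on $A^0+K$ put $|DF|=\sup\{|D_uF|:u\in\mathcal Z,\ |u|\le1\}$. We claim that
\begin{equation}\label{eq:PK}
\Var F(a)\le C\,\E|DF(a)|^2 .
\end{equation}
Let $\gamma_k$ be the unit flow around the $k$th coordinate axis of $T$. The flows $\gamma_k$ and the range of $\curl$ span $\mathcal Z$. So we may write
\[
a=A^0+\curl\theta+\sum_kt_k\gamma_k,
\]
where $(\theta,t)\in\T^P\times\T^d$ has density proportional to $e^{W(a)}$. Given $t$, the law of $\theta$ is $\nu_A$ for some $A$ with $\nabla^*A=-\varrho$. Since $\|\curl\|^2\le8d$, we obtain
\begin{equation}\label{eq:Pt}
\Var(F\mid t)\le8d\kappa\,\E\big(|DF|^2\mid t\big).
\end{equation}

Let $u_k$ be the average of all translates of $\gamma_k$. Then $|u_k|^2=L^{2-d}\le1$, and $u_k-\gamma_k$ is in the range of $\curl$. Under an integral in $\theta$ we can therefore replace $D_{\gamma_k}$ by $D_{u_k}$. If $z(t)$ is the density of $t$, this gives
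\begin{align*}
\partial_{t_k}\E(F\mid t)&=\E(D_{u_k}F\mid t)+\Cov(F,D_{u_k}W\mid t),\\
\partial^2_{t_k}\log z(t)&=\E(D^2_{u_k}W\mid t)+\Var(D_{u_k}W\mid t).
\end{align*}
The Hessian of $W$ on $\T^B$ is diagonal and bounded, so \eqref{eq:Pt} yields $\Var(D_{u_k}W\mid t)\le C$. By the second identity, the periodic function $\log z$ has bounded oscillation. Hence the law of $t$ satisfies a Poincar\'e inequality with constant $C$. By the first identity and \eqref{eq:Pt},
\[
|\partial_{t_k}\E(F\mid t)|^2\le C\,\E(|DF|^2\mid t).
\]
This bounds $\Var\E(F\mid t)$, and \eqref{eq:PK} follows.

\textbf{Step 3} (return to the charges). Let $f$ be bounded on $\Omega$ and put $F(a)=\E(f(q)\mid a)$. Moving $E$ in a direction $u\in\mathcal Z$ does not change $q$. Hence
\[
D_uF=-\beta\Cov\big(f,\langle u,E\rangle\mid a\big).
\]
Given $a$, the $E_e$ are independent with bounded variances, so $|DF|^2\le C\Var(f\mid a)$. By \eqref{eq:PK},
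\begin{equation}\label{eq:cons}
\Var f=\E\Var(f\mid a)+\Var F\le C\,\E\Var(f\mid a).
\end{equation}

For $|s|\le\pi$, the law $p(k)\propto e^{-\beta(s+2\pi k)^2/2}$ on $\Z$ has a mode at $0$. It satisfies $\sum_{j\ge k}p(\pm j)\le Cp(\pm k)$ for $k\ge1$. Cheeger's inequality gives
\[
\Var_pg\le C\sum_k\min(p(k),p(k+1))\,(g(k+1)-g(k))^2.
\]
Tensorizing and averaging over $a$, we get
\[
\E\Var(f\mid a)\le C\sum_{e,q}\big(f(q^{+e})-f(q)\big)^2\int_{\Gamma_q}\min\big(\rho(E),\rho(E+2\pi1_e)\big)\,dE .
\]
Translation by $2\pi1_e$ maps $\Gamma_q$ onto $\Gamma_{q^{+e}}$. So the integral is at most the minimum of $\mu_\beta^\varrho(q)$ and $\mu_\beta^\varrho(q^{+e})$, and the result follows from \eqref{eq:cons}.
\end{proof}

We shall verify \eqref{eq:P} by the following form of the Dobrushin--Shlosman criterion \cite{DS}. For $Q\subset P$, consider the conditional laws of $\nu_A$ in $Q$ given $\theta$, respectively $\theta'$, outside $Q$. Let $H_Q(\theta,\theta')$ be the least expected number of disagreements in $Q$ among couplings of these two laws.

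\begin{lemma}\label{lem:block}
Let $\mathcal B$ be a family of subsets of $P$ of cardinality at most $k$, which covers each plaquette exactly $m$ times. Suppose that
\[
\sum_{Q\in\mathcal B,\ Q\not\ni x}H_Q(\theta,\theta')\le m/2
\]
whenever $\theta$ and $\theta'$ differ only at $x$. Then \eqref{eq:P} holds with $\kappa=\kappa(d,\beta,k)$.
\end{lemma}

\begin{proof}
Let $\E_Q$ be the conditional expectation given the angles outside $Q$, and put $R=|\mathcal B|^{-1}\sum_Q\E_Q$. Let $[F]$ be the largest change of $F$ under a change of one coordinate. If $\theta$ and $\theta'$ differ only at $x$, then $|\E_QF(\theta)-\E_QF(\theta')|$ vanishes for $Q\ni x$, and is at most $(1+H_Q)[F]$ otherwise. Thus $[RF]\le r[F]$ with $r=1-m/(2|\mathcal B|)$.

It follows that $\Var(R^jF)\le C_Fr^{2j}$ for bounded $F$. As $R$ is self-adjoint, its spectrum on centred functions is bounded by $r$. This means that
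\[
\frac m2\Var F\le\sum_Q\E\Var_QF.
\]
The conditional densities in each $Q$ are bounded above and below. Hence $\Var_QF\le C(d,\beta,k)\,\E_Q\sum_{x\in Q}|\partial_{\theta_x}F|^2$, which completes the proof.
\end{proof}

\begin{corollary}\label{cor:high}
There is $\beta_1(d)>0$ such that $\gap(\mu^\varrho_\beta)\ge c(d,\beta)$ for all $\beta\le\beta_1(d)$, all $L$ and all $\varrho$.
\end{corollary}

\begin{proof}
A plaquette shares an edge with at most $8d$ others. By \eqref{eq:v}, the oscillation of $\log v$ tends to $0$ as $\beta\to0$. For small $\beta$, Lemma \ref{lem:block} therefore applies to the family of singletons, for every $A$. Now use Proposition \ref{prop:red}.
\end{proof}

\section{Markov property and monotonicity}\label{sec:mon}

In this section and the next, $\beta<\beta_{\rm BKT}$ and we work on $\Z^2$. For finite $\Lambda\subset\Z^2$, let $\partial\Lambda$ be its outer vertex boundary. For $\tau\in\T^{\partial\Lambda}$, let $\nu^\tau_\Lambda$ be the Villain measure on the edges touching $\Lambda$, with boundary condition $\tau$. Put $Q_r(y)=y+\{-r,\dots,r\}^2$.

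We approximate the Villain model by XY models, as in \cite{AHPS}. Replace every edge by a path of $n$ \emph{links}, where $3$ divides $n$, and give the link $uw$ the weight $e^{J\cos(\theta_u-\theta_w)}$ with $J=n\beta$. The words \emph{site} and \emph{edge} will refer to the original lattice. By the local limit theorem, the normalized weights of paths of $n$ links and of $n/3$ links converge uniformly to heat kernels on $\T$. In particular, the law of the angles at the sites converges to $\nu^\tau_\Lambda$.

Fix a finite set $\Lambda_*$ containing all the domains under consideration. For $n$ large, depending on $\Lambda_*$, the following hold with constants that depend only on $\beta$.
\begin{itemize}
\item[(a)] The angle at a site has density at most $C$.
\item[(b)] Given the angles at the sites, different edges are independent. With probability at least $\eta>0$, an edge carries an angle in $(0,\pi/2)$ and an angle in $(\pi,3\pi/2)$.
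\item[(c)] In $Q_r(y)\subset\Lambda_*$ with boundary condition $0$, we have $\E\cos\theta_y\le Ce^{-cr}$.
\end{itemize}
For (b), look at the points at one third and two thirds of the edge. For (c), identify the boundary to a single vertex. The Lieb--Rivasseau inequality for XY models (\cite{Li}, \cite{Ri}) gives
\[
\E\cos\theta_y\le\sum_{z:\,\dist(y,z)=r}\E^{\rm free}_{Q_r(y)}\cos(\theta_y-\theta_z).
\]
As $n\to\infty$, the right side has a limit which is at most $\sum_zg_\beta(z-y)\le Ce^{-cr}$. Only finitely many $r$ are involved, so (c) follows.

We now recall the random cluster representation of \cite{Cha}; see also \cite{DF} and \cite{DL}. Write
\[
e^{i\theta_u}=\xi_u\cos\varphi_u+i\zeta_u\sin\varphi_u,\qquad\varphi_u\in[0,\pi/2],\quad\xi_u,\zeta_u\in\{\pm1\}.
\]
Given $\varphi$, the signs $\xi$ and $\zeta$ are independent Ising models with couplings
\[
J_{uw}=J\cos\varphi_u\cos\varphi_w,\qquad J'_{uw}=J\sin\varphi_u\sin\varphi_w .
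\]
Let $\omega$ and $\omega'$ be their Edwards--Sokal bond configurations, and let $\PP^\tau_\Lambda$ be the joint law of $(\theta,\omega,\omega')$. Given $(\varphi,\omega,\omega')$, the sign $\xi$ is constant on the clusters of $\omega$, and $\zeta$ is constant on those of $\omega'$. Clusters avoiding $\partial\Lambda$ have independent uniform signs.

For an edge $e$, put $\omega_e=1$ if all its links are open in $\omega$, and $\omega_e=0$ otherwise. Define $\omega'_e$ in the same way. On the event in (b) both signs change along the edge, so that $\omega_e=\omega'_e=0$.

A \emph{cluster boundary condition} $b$ consists of values of $\varphi$ on $\partial\Lambda$ and two partitions $\mathfrak p,\mathfrak p'$ of $\partial\Lambda$. Define
\[
\Phi^b_\Lambda(d\varphi,\omega,\omega')\propto2^{k(\omega,\mathfrak p)+k(\omega',\mathfrak p')}\prod_{uw}\chi(J_{uw},\omega_{uw})\,\chi(J'_{uw},\omega'_{uw})\,d\varphi .
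\]
Here $\chi(s,0)=e^{-s}$, $\chi(s,1)=2\sinh s$, and $k(\omega,\mathfrak p)$ is the number of clusters after each class of $\mathfrak p$ has been identified to a point.

These measures have the Markov property. For $U\subset\Lambda$, call a variable \emph{inside} $U$ if it sits at a site of $U$ or in the interior of an edge touching $U$. Given all other variables, the law of those inside $U$ is $\Phi_U^{b'}$, where $b'$ records the outside values and connections.

Under $\PP^\tau_\Lambda$ the law of $(\varphi,\omega,\omega')$ is
\begin{equation}\label{eq:cond}
\Phi_\Lambda^{b(\tau)}(\,\cdot\mid\mathcal D_\tau).
\end{equation}
In $b(\tau)$ the values of $\varphi$ are those of $\tau$, and both partitions have a single class. The event $\mathcal D_\tau$ says that $\omega$ joins no two boundary sites with opposite $\xi$, and $\omega'$ joins no two with opposite $\zeta$. If $\tau$ takes values in one quadrant, there is no conditioning.

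We order configurations by declaring that a larger one has smaller $\varphi$, larger $\omega$ and smaller $\omega'$. A larger boundary condition has smaller $\varphi$, coarser $\mathfrak p$ and finer $\mathfrak p'$.

\begin{lemma}\label{lem:mon}
The measure $\Phi_\Lambda^b$ is stochastically increasing in $b$. The largest and the smallest of these measures are the laws \eqref{eq:cond} for $\tau\equiv0$ and $\tau\equiv\pi/2$ respectively.
\end{lemma}

\begin{proof}
The density of $\varphi$ is a product of two Ising partition functions. The derivative of its logarithm in $\varphi_u$ is
\[
J\sum_{w\sim u}\Big(\cos\varphi_u\sin\varphi_w\,\langle\zeta_u\zeta_w\rangle-\sin\varphi_u\cos\varphi_w\,\langle\xi_u\xi_w\rangle\Big),
\]
where the brackets are Ising expectations. By Griffiths' inequalities, this expression increases with each of the other coordinates of $\varphi$ and decreases with $b$. The one-vertex conditional laws are thus ordered, and Holley's criterion shows that $\varphi$ is stochastically decreasing in $b$.

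Given $\varphi$, the configurations $\omega$ and $\omega'$ are independent random cluster models. Each increases with its couplings and with its wiring \cite{Gr}. This proves the first claim. If $\varphi=0$ on $\partial\Lambda$, the boundary links are closed in $\omega'$, so $\mathfrak p'$ plays no role. The case $\varphi=\pi/2$ is symmetric, and the second claim follows.
\end{proof}

\begin{lemma}\label{lem:loc}
Let $Q_r(y)\subset\Lambda$, and let $b,\tilde b$ be cluster boundary conditions.
\begin{itemize}
\item[i)] Under $\Phi^b_\Lambda$, the probability that $y$ is joined to $\partial Q_r(y)$ in $\omega$ or in $\omega'$ is at most $Ce^{-cr}$.
\item[ii)] If $X$ is $\varphi_y$, or $\omega_e$ or $\omega'_e$ for an edge $e=yz$, then $|\Phi^b_\Lambda(X)-\Phi^{\tilde b}_\Lambda(X)|\le Ce^{-cr}$.
\end{itemize}
\end{lemma}

\begin{proof}
Each of the two connection events and each observable $X$ is monotone. By the Markov property and Lemma \ref{lem:mon}, we may take $\Lambda=Q_r(y)$ with $r\ge1$, and consider only the two extreme measures.

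i) By symmetry it suffices to treat $\omega$ with $\tau\equiv0$. Let $G$ be the event that $y$ is joined to the boundary. Then $\E\cos\theta_y=\E(|\cos\theta_y|1_G)$. By (a) and (c), the probability of $G$ is at most $Cs+Ce^{-cr}/s$ for every $s>0$. Take $s=e^{-cr/2}$.

ii) The conditional expectation of $X$ given the angles at the sites is a bounded function of $(\theta_y,\theta_z)$ which does not depend on $\tau$. So we need to bound the total variation distance between the laws of this pair for $\tau\equiv0$ and $\tau\equiv\pi/2$. By rotation invariance we may use $\tau\equiv\pi/4$ and $\tau\equiv3\pi/4$ instead. These two systems differ only by the sign of $\xi$ on the boundary clusters of $\omega$. The distance is thus at most the probability that $y$ or $z$ lies in such a cluster, and i) applies.
\end{proof}

\section{Boundary conditions}

Because of the conditioning in \eqref{eq:cond}, Lemma \ref{lem:loc} does not apply to a general $\tau$. In the plane, however, the conditioning can force only a bounded number of long arms, and these can be cut at a bounded cost. A count of this kind is used for Potts interfaces in \cite{CDIV}.

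Below, $\epsilon(r)$ denotes a nonincreasing function, depending only on $\beta$, which decays faster than every power of $r$. It may change from line to line.

\begin{lemma}\label{lem:arms}
If $Q_r(y)\subset\Lambda$ then, for every $\tau$,
\[
\PP^\tau_\Lambda\big(y\text{ is joined to }\partial Q_r(y)\text{ in }\omega\text{ or in }\omega'\big)\le\epsilon(r).
\]
\end{lemma}

\begin{proof}
By symmetry we consider only $\omega$, and we take $y=0$. Let $r\ge1$ and $Q=Q_{2r}(0)\subset\Lambda_*$, and let $\mathcal C$ be the set of sites of $Q$ joined to $\partial Q$. We first prove that
\begin{equation}\label{eq:ann}
\sup_\tau\PP_Q^\tau\big(\mathcal C\cap Q_r(0)\ne\emptyset\big)\le C/r .
\end{equation}

\textbf{Step 1} (volume). Tile the plane by squares of side $s$. Call a tile \emph{interior} if its $s$-neighbourhood lies in $Q$. Call an interior tile \emph{bad} if one of its sites $z$ is joined to $\partial Q_s(z)$.

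Work under $\Phi^{b(\tau)}_Q$. Given the variables outside the $s$-neighbourhood of an interior tile, that tile is bad with probability at most $\delta=Cs^2e^{-cs}$, by Lemma \ref{lem:loc}. Among any $j$ interior tiles, at least $j/16$ have disjoint and nonadjacent neighbourhoods. So all $j$ are bad with probability at most $\delta^{j/16}$.

There are at most $Cr$ non-interior tiles meeting $Q$. Together with the tiles meeting $\mathcal C$ they form a connected set, which contains a fixed corner tile and all of whose interior tiles are bad. There are at most $C^k$ connected sets of $k$ tiles containing a given tile. Fix $s$ so that $C\delta^{1/32}\le e^{-1}$. For all large constants $N$ we obtain
\[
\Phi_Q^{b(\tau)}(|\mathcal C|\ge Nr)\le\sum_{k\ge Nr/s^2}C^k\delta^{k/32}\le2e^{-Nr/s^2}.
\]

The measure $\Phi_Q^{b(\tau)}$ comes from an angle boundary condition, namely $\tau$ folded into the first quadrant. The event $\mathcal D_\tau$ holds if $\omega_e=\omega'_e=0$ on all edges touching $\partial Q$, and there are at most $20r$ of them. Hence (b) gives $\Phi_Q^{b(\tau)}(\mathcal D_\tau)\ge\eta^{20r}$. By \eqref{eq:cond}, we can fix $N=N(\beta)$ such that
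\begin{equation}\label{eq:vol}
\PP^\tau_Q(|\mathcal C|\ge Nr)\le2e^{-r}.
\end{equation}

\textbf{Step 2} (cutting). For $r\le k\le2r$, let $N_k$ be the number of sites of norm $k$ joined to $\partial Q$ through sites of norm at least $k$. Each such site has at most one neighbour of norm $k-1$. If the edges leading to these neighbours are all closed, then $N_{k-1}=0$. These edges are not used in the definition of $N_k$. Conditioning on the angles at the sites and using (b), we find
\[
\PP_Q^\tau(N_k\ge1,\ N_{k-1}=0)\ge\eta^{2N}\,\PP_Q^\tau(1\le N_k\le2N),\qquad r<k\le2r .
\]
The events on the left are disjoint. Thus the expected number of $k\in(r,2r]$ with $1\le N_k\le2N$ is at most $\eta^{-2N}$. If $\mathcal C$ meets $Q_r(0)$ and $|\mathcal C|<Nr$, this number is at least $r/2$. Markov's inequality and \eqref{eq:vol} prove \eqref{eq:ann}.

\textbf{Step 3} (iteration). A path from $0$ to $\partial Q_r(0)$ crosses from $Q_{3^j}(0)$ to $\partial Q_{2\cdot3^j}(0)$ whenever $2\cdot3^j\le r$. Condition on the angles and bonds outside $Q_{2\cdot3^j}(0)$. These determine the crossings at the larger scales, and the conditional law inside is again of the form $\PP^{\tau'}$. By \eqref{eq:ann}, the probability of all the crossings is at most
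\[
\prod_{j\ge0:\ 2\cdot3^j\le r}\min(1,C3^{-j})\le\epsilon(r).
\]
\end{proof}

We can now return to the Villain model.

\begin{proposition}\label{prop:weak}
For every finite $\Lambda\subset\Z^2$ and all $\tau,\tilde\tau$, there is a coupling of $\nu_\Lambda^\tau$ and $\nu_\Lambda^{\tilde\tau}$ such that
\[
\PP(\theta_y\ne\tilde\theta_y)\le\epsilon\big(\dist(y,\Lambda^c)\big)\qquad\text{for all }y\in\Lambda .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1} (removing the conditioning). Take $\Lambda_*=\Lambda$ and $n$ large. Sample independently two configurations with the laws \eqref{eq:cond} for $\tau$ and $\tilde\tau$. Let $\mathcal K$ consist of $\Lambda^c$ and of all sites joined to $\partial\Lambda$ in one of the four bond configurations. Let $U$ be the set of sites which are neither in $\mathcal K$ nor adjacent to it.

For a fixed set $U_0$, the event $\{U=U_0\}$ depends only on edges not touching $U_0$. Indeed, $\mathcal K$ is found by examining only the edges touching $\mathcal K$. On this event the same edges decide $\mathcal D_\tau$ and $\mathcal D_{\tilde\tau}$. Consequently, given $U$ and both configurations outside $U$, the laws inside are unconditioned measures $\Phi_U^b$ and $\Phi_U^{\tilde b}$.

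Resample the two configurations inside $U$ so that both lie below one sample of the largest measure of Lemma \ref{lem:mon}. By Lemma \ref{lem:loc} ii), if $Q_r(z)\subset U$, each of the observables listed there at the site $z$ satisfies
\begin{equation}\label{eq:close}
\E\big(|X-\tilde X|\,\big|\,U\big)\le Ce^{-cr}.
\end{equation}

\textbf{Step 2} (signs). Attach two independent uniform signs to every site, one for $\xi$ and one for $\zeta$. In both systems, give a cluster which contains a site and avoids the boundary the sign of its lexicographically first site. This produces angles at the sites with the correct laws.

Let $r=\lfloor\dist(y,\Lambda^c)/5\rfloor\ge1$. Lemma \ref{lem:arms} and a union bound over $Q_{2r+1}(y)$ show that $Q_{2r}(y)\subset U$ except with probability $\epsilon(r)$. On that event we apply \eqref{eq:close} and Lemma \ref{lem:loc} i). Except with conditional probability $Cr^2e^{-cr}$, the variables $\omega_e,\omega'_e$ of the two systems agree on all edges touching $Q_r(y)$, and the clusters of $y$ do not reach $\partial Q_r(y)$. In that case the signs at $y$ agree. Using also \eqref{eq:close} for $\varphi_y$, we obtain
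\begin{equation}\label{eq:W}
\E\big|e^{i\theta_y}-e^{i\tilde\theta_y}\big|\le\epsilon\big(\dist(y,\Lambda^c)\big),\qquad y\in\Lambda .
\end{equation}
Letting $n\to\infty$ along a subsequence gives a coupling of the two Villain measures which satisfies \eqref{eq:W}.

\textbf{Step 3} (exact agreement). Resample the even sites of $\Lambda$ given the odd ones, using maximal couplings. The conditional density at a site is a Lipschitz function of the four neighbouring angles. Hence the probability of disagreement at an even site $y$ is at most $C\sum_{z\sim y}\E|e^{i\theta_z}-e^{i\tilde\theta_z}|$. Then resample the odd sites in the same way. An odd site agrees whenever its four neighbours do. The proposition follows.
\end{proof}

The last step adapts the theorem of Martinelli, Olivieri and Schonmann \cite{MOS} that weak mixing implies strong mixing in the plane. We give a direct proof of the form we need.

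\begin{corollary}\label{cor:strong}
There is $\ell=\ell(\beta)$ with the following property. Let $Q$ be a square of side $\ell$, and let $\tau,\tilde\tau$ differ at a single site $x\in\partial Q$. Then $\nu_Q^\tau$ and $\nu_Q^{\tilde\tau}$ can be coupled so that the expected number of disagreements is at most $\ell/8$.
\end{corollary}

\begin{proof}
Put $h=\lfloor\ell^{1/8}\rfloor$ and, for $0\le k\le h$,
\[
S_k=\{y\in Q:|y-x|_1=kh\},\qquad\Lambda_k=\{y\in Q:|y-x|_1>kh\}.
\]
Let $k\ge1$, and suppose that both configurations have been sampled outside $\Lambda_{k-1}$. For $y\in S_k$ we have
\[
\dist(y,\Lambda_{k-1}^c)\ge\min\big(h/2,\dist(y,Q^c)\big).
\]
Moreover $|S_k|\le4h^2$, and at most $8$ points of $S_k$ lie at any given distance from $Q^c$. By Proposition \ref{prop:weak}, the configurations can be made equal on $\{y\in S_k:\dist(y,Q^c)\ge j_0\}$ except with probability
\[
8\sum_{j\ge j_0}\epsilon(j)+4h^2\epsilon(h/2).
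\]
This is at most $1/2$ for a suitable $j_0=j_0(\beta)$ and all large $\ell$.

At most $8j_0$ sites of $S_k$ remain. In both systems their conditional joint density is at least $c^{8j_0}$. So we can obtain agreement on all of $S_k$ with probability at least $p_0=p_0(\beta)>0$.

If this succeeds, the conditional laws in $\Lambda_k$ coincide, and we couple them identically. Otherwise we sample the rest of $Q\setminus\Lambda_k$ and pass to $k+1$. The expected number of disagreements is at most
\[
(2h^2+1)^2+\ell^2(1-p_0)^h=O(\sqrt\ell).
\]
\end{proof}

\section{Background charges}

We return to $d\ge2$. To treat Riesz gases we need to know that, at high temperature, the partition function in \eqref{eq:back} depends only weakly on the background.

\begin{lemma}\label{lem:hess}
There are $\beta_2(d)>0$ and $C_d<\infty$ such that, for $\beta\le\beta_2(d)$, all $L$, and all $\varrho,u\in\R^T$ with zero sum,
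\[
|D_u^2\log Z_\beta(\varrho)|\le C_d\,e^{-1/(4\beta)}|u|^2 .
\]
\end{lemma}

\begin{proof}
By Poisson summation, $Z_\beta(\varrho)$ is a constant multiple of
\begin{equation}\label{eq:dual}
\sum_h\exp\Big(-\frac{|\nabla h|^2}{2\beta}+i\langle h,\varrho\rangle\Big),
\end{equation}
where $h$ runs over integer functions on $T$ modulo constants. We write this sum as a polymer partition function.

Call two edges adjacent if they lie in a common plaquette, and split the support of $\nabla h$ into components. The restriction of $\nabla h$ to a component has zero circulation around every plaquette. Call a component \emph{small} if it has fewer than $L/4$ edges, and \emph{large} otherwise. A small component is avoided by a loop around the torus in each coordinate direction. The restriction of $\nabla h$ to it is therefore the gradient of an integer function, which we take to vanish outside the smallest box containing the component. The restriction to the union of the large components is then also a gradient, of a function which we take to vanish at the origin.

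A \emph{polymer} $\gamma$ is a nonzero integer gradient $\nabla h_\gamma$, normalized in this way, whose support is either one small component or a union of large components. Two polymers are compatible if their supports are disjoint and nonadjacent and they are not both of the second kind. Then \eqref{eq:dual} is the sum, over compatible families, of the products of the weights
\[
\exp\Big(-\frac{|\nabla h_\gamma|^2}{2\beta}+i\langle h_\gamma,\varrho\rangle\Big).
\]
With $|\gamma|=\|\nabla h_\gamma\|_1$, such a weight has modulus at most $e^{-|\gamma|/(2\beta)}$.

Let $C_0=C_0(d)$ be large. Counting connected sets of edges, we see that the sum of $e^{-C_0|\gamma|}$ over polymers of the first kind through a given edge is at most $1$. The sum over all polymers of the second kind is at most $\exp(dL^de^{-C_0L/8})-1\le1$. Hence for small $\beta$
\[
\sum_{\gamma'\text{ incompatible with }\gamma}e^{-|\gamma'|/(2\beta)}\,e^{|\gamma'|+|\gamma'|/(4\beta)}\le|\gamma| .
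\]
This is the Koteck\'y--Preiss condition (\cite{KP}, \cite{Ue}). It implies that the logarithm of \eqref{eq:dual} is an absolutely convergent sum $\sum_Xc_Xe^{i\langle h_X,\varrho\rangle}$ over clusters of polymers, with coefficients independent of $\varrho$, and that
\[
\sum_{X\text{ incompatible with }\gamma}|c_X|e^{|X|/(4\beta)}\le|\gamma|.
\]
Here $h_X$ and $|X|$ are the sums of $h_{\gamma'}$ and $|\gamma'|$ over the cluster, with multiplicity.

Choose for every cluster an endpoint $x_X$ of one of its edges. Taking $\gamma=\nabla1_x$ above gives
\[
\sum_{X:\ x_X=x,\ |X|=s}|c_X|\le2d\,e^{-s/(4\beta)}.
\]
If $|X|=s$, then $|h_X|\le s$, and $h_X$ is supported within distance $2s$ of $x_X$. When $X$ contains a polymer of the second kind, the latter holds because $2s\ge L/2$. By the Cauchy--Schwarz inequality,
\[
|D_u^2\log Z_\beta(\varrho)|\le\sum_X|c_X|\langle h_X,u\rangle^2\le2d\,|u|^2\sum_{s\ge1}s^2(4s+1)^{2d}e^{-s/(4\beta)} ,
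\]
which proves the lemma.
\end{proof}

\section{Ergodicity}

Recall that the measures $\mu_{\alpha,\beta}$ were defined in \eqref{eq:mu}, on the torus of side $L$.

\begin{theorem}\label{thm:main}
Let $d=2$. For every $0<\beta<\beta_{\rm BKT}$ there is $c(\beta)>0$ such that the Kawasaki dynamics of the Coulomb gas satisfies
\[
\gap(\mu_{1,\beta})\ge c(\beta)\qquad\text{for all }L\ge3 .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:red}, it suffices to prove \eqref{eq:P} uniformly in $L$ and in $A$ with $\nabla^*A=0$. Let $\ell$ be given by Corollary \ref{cor:strong}. If $L<\ell+3$, the density of $\nu_A$ is bounded above and below by constants depending on $\beta$, and \eqref{eq:P} holds.

Let $L\ge\ell+3$. The plaquettes are the sites of the dual torus, and $(\curl\theta)_e$ is the difference of $\theta$ across $e$. The condition $\nabla^*A=0$ says that $A$ has zero circulation around every dual plaquette. So $A$ is a gradient on every dual square of side $\ell+2$. After a rotation of each angle, the conditional laws of $\nu_A$ in a square of side $\ell$ are therefore Villain measures.

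Apply Lemma \ref{lem:block} to the family of all squares of side $\ell$. A site belongs to $m=\ell^2$ of them and lies on the outer boundary of $4\ell$ of them. By Corollary \ref{cor:strong}, the sum in the lemma is at most $4\ell\cdot\ell/8=m/2$.
\end{proof}

\begin{theorem}\label{thm:riesz}
For every $d\ge2$ there is $\beta_0(d)>0$ such that, for $0<\beta\le\beta_0(d)$, $0\le\alpha\le1$ and $L\ge3$,
\[
c(d,\beta)\,\lambda_L^{1-\alpha}\le\gap(\mu_{\alpha,\beta})\le16\pi^2\beta\,\lambda_L^{1-\alpha}.
\]
In particular, the relaxation time has order $L^{2-2\alpha}$.
\end{theorem}

\begin{proof}
\textbf{Step 1} (a random background). We use a Gaussian decomposition in the manner of \cite{BB}. Put
\[
p=2\pi q,\qquad\beta'=16d\beta,\qquad S=\frac{M^\alpha}\beta-\frac M{\beta'} .
\]
Since $M\le4dM^\alpha$, we have
\begin{equation}\label{eq:S}
\frac{3M^\alpha}{4\beta}\le S\le\frac{M^\alpha}\beta\le\frac{4d}\beta .
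\end{equation}
Let the pair $(q,\varrho)$, with $\sum_x\varrho_x=0$, have weight
\[
\exp\Big(-\frac{\beta'}2\big\langle p-\varrho,M^{-1}(p-\varrho)\big\rangle-\frac12\langle\varrho,S^{-1}\varrho\rangle\Big).
\]
Integrating over $\varrho$ shows that $q$ has law $\mu=\mu_{\alpha,\beta}$. Given $\varrho$, its law is $\mu^\varrho_{\beta'}$. The density of $\varrho$ is proportional to $e^{-V}$, where
\[
V(\varrho)=\tfrac12\langle\varrho,S^{-1}\varrho\rangle-\log Z_{\beta'}(\varrho).
\]
Choose $\beta_0$ so that $\beta\le\beta_0$ implies $\beta'\le\min(\beta_1,\beta_2)$ and $C_de^{-1/(4\beta')}\le\beta/(8d)$. Then Lemma \ref{lem:hess} and \eqref{eq:S} give
\begin{equation}\label{eq:V}
\tfrac12S^{-1}\le\operatorname{Hess}V\le\tfrac32S^{-1}.
\end{equation}

\textbf{Step 2} (lower bound). For bounded $f$ put $F(\varrho)=\E(f\mid\varrho)$ and $w=\Cov(f,p\mid\varrho)$. The gradient of $F$ is $\beta'M^{-1}w$.

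Corollary \ref{cor:high} gives $\Var(\langle\psi,p\rangle\mid\varrho)\le C\langle\psi,M\psi\rangle$ for every $\psi$ with zero sum. Taking $\psi=M^{-1}w$ and using the Cauchy--Schwarz inequality, we get
\[
\langle w,M^{-1}w\rangle\le C\Var(f\mid\varrho).
\]
The Brascamp--Lieb inequality \cite{BrL} bounds $\Var F$ by the expectation of the form $(\operatorname{Hess}V)^{-1}$ evaluated on the gradient of $F$. With \eqref{eq:S} and \eqref{eq:V} it yields
\[
\Var F\le\frac{2\beta'^2}\beta\,\E\langle w,M^{\alpha-2}w\rangle\le C\lambda_L^{\alpha-1}\,\E\Var(f\mid\varrho).
\]
Finally, by Corollary \ref{cor:high} and the concavity of the minimum,
\[
\E\Var(f\mid\varrho)\le C\,\E\,\mathcal E_{\mu^\varrho_{\beta'}}(f)\le C\,\mathcal E_\mu(f).
\]
As $\lambda_L^{\alpha-1}\ge1/3$, adding the last two bounds gives $\Var_\mu f\le C\lambda_L^{\alpha-1}\mathcal E_\mu(f)$.

\textbf{Step 3} (upper bound). Let $\psi$ be a unit eigenvector of $M$ with eigenvalue $\lambda_L$. Put $f=\langle\psi,p\rangle$ and $Y=\langle\psi,\varrho\rangle$. Integration by parts and the Cauchy--Schwarz inequality give $\Var Y\cdot\E D_\psi^2V\ge1$. By \eqref{eq:S} and \eqref{eq:V}, it follows that $\Var Y\ge\lambda_L^\alpha/(2\beta)$.

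Given $q$, the variable $Y$ is Gaussian. Its mean is $sf$ for a constant $s\in[0,1]$, and its variance is at most $\lambda_L/\beta'\le\lambda_L^\alpha/(4\beta)$. Hence $\Var_\mu f\ge\lambda_L^\alpha/(4\beta)$. On the other hand $\mathcal E_\mu(f)\le4\pi^2|\nabla\psi|^2=4\pi^2\lambda_L$, and the upper bound follows.
\end{proof}

\begin{corollary}
Let $\mu=\mu_{1,\beta}$, where either $d=2$ and $\beta<\beta_{\rm BKT}$, or $d\ge3$ and $\beta\le\beta_0(d)$. There is $c>0$, independent of $L$, such that
\[
\|e^{t\mathcal L}f-\mu(f)\|_{L^2(\mu)}\le e^{-ct}\,\|f-\mu(f)\|_{L^2(\mu)},\qquad f\in L^2(\mu),\ t\ge0 .
\]
\end{corollary}

\begin{proof}
Apply the spectral theorem together with Theorems \ref{thm:main} and \ref{thm:riesz}.
\end{proof}

\begin{remark}
In the plane, \eqref{eq:P} cannot hold uniformly in $L$ beyond $\beta_{\rm BKT}$. Indeed, take $A=0$ and $F=\sum_x\cos\theta_x$. By Ginibre's inequality, a uniform constant would force $\sum_xg_\beta(x)<\infty$. Iterating the Lieb--Rivasseau inequality then gives exponential decay (see \cite{AHPS}). We expect that $\gap(\mu_{1,\beta})$ itself tends to $0$ for $\beta\ge\beta_{\rm BKT}$, because of long-lived large dipoles, but we do not prove this.
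\end{remark}

\begin{remark}
All integer charges are allowed in $\Omega$, and Step 1 of Proposition \ref{prop:red} depends on this. Our results do not cover gases with an exclusion rule, nor low temperatures in dimension $d\ge3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled, J. Shapiro, Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models, arXiv:2110.09498.

\bibitem{AHNS} V. Ambegaokar, B. I. Halperin, D. R. Nelson, E. D. Siggia, Dynamics of superfluid films, Phys. Rev. B 21 (1980).

\bibitem{BB} R. Bauerschmidt, T. Bodineau, A very simple proof of the LSI for high temperature spin systems, J. Funct. Anal. 276 (2019).

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, J. Funct. Anal. 232 (2006).

\bibitem{BL} J. Boursier, T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

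\bibitem{BrL} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, J. Funct. Anal. 22 (1976).

\bibitem{Br} D. Brydges, A rigorous approach to Debye screening in dilute classical Coulomb systems, Comm. Math. Phys. 58 (1978).

\bibitem{CM} N. Cancrini, F. Martinelli, On the spectral gap of Kawasaki dynamics under a mixing condition revisited, J. Math. Phys. 41 (2000).

\bibitem{Ch} D. Chafa\"{\i}, An optimal Poincar\'e inequality for the complex Ginibre log-gas, arXiv:2608.19358.

\bibitem{Cha} L. Chayes, Discontinuity of the spin-wave stiffness for the two-dimensional XY model, Comm. Math. Phys. 197 (1998).

\bibitem{CDIV} L. Coquille, H. Duminil-Copin, D. Ioffe, Y. Velenik, On the Gibbs states of the noncritical Potts model on $\Z^2$, Probab. Theory Related Fields 158 (2014).

\bibitem{DL} L. D'Alimonte, P. Lammers, Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas, preprint (2026).

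\bibitem{DS} R. L. Dobrushin, S. B. Shlosman, Constructive criterion for the uniqueness of Gibbs field, in \emph{Statistical Physics and Dynamical Systems}, Birkh\"auser, 1985.

\bibitem{DF} J. Dub\'edat, H. Falconet, Random clusters in the Villain and XY models, preprint (2022).

\bibitem{FS} J. Fr\"ohlich, T. Spencer, The Kosterlitz--Thouless transition in two-dimensional Abelian spin systems and the Coulomb gas, Comm. Math. Phys. 81 (1981).

\bibitem{GS} C. Garban, A. Sep\'ulveda, Quantitative bounds on vortex fluctuations in 2d Coulomb gas and maximum of the integer-valued Gaussian free field, Proc. London Math. Soc. 127 (2023).

\bibitem{Gi} J. Ginibre, General formulation of Griffiths' inequalities, Comm. Math. Phys. 16 (1970).

\bibitem{Gr} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{KT} J. M. Kosterlitz, D. J. Thouless, Ordering, metastability and phase transitions in two-dimensional systems, J. Phys. C 6 (1973).

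\bibitem{KP} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. 103 (1986).

\bibitem{Li} E. H. Lieb, A refinement of Simon's correlation inequality, Comm. Math. Phys. 77 (1980).

\bibitem{LY} S. L. Lu, H.-T. Yau, Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics, Comm. Math. Phys. 156 (1993).

\bibitem{MR} A. C. Maggs, V. Rossetto, Local simulation algorithms for Coulomb interactions, Phys. Rev. Lett. 88 (2002).

\bibitem{MOS} F. Martinelli, E. Olivieri, R. H. Schonmann, For 2-D lattice spin systems weak mixing implies strong mixing, Comm. Math. Phys. 165 (1994).

\bibitem{Ri} V. Rivasseau, Lieb's correlation inequality for plane rotors, Comm. Math. Phys. 77 (1980).

\bibitem{Su} K. Suzuki, Spectral gap for unlabelled Ginibre interacting Brownian motion, arXiv:2608.17437.

\bibitem{Ue} D. Ueltschi, Cluster expansions and correlation functions, Moscow Math. J. 4 (2004).

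\bibitem{WWJ} H. Weber, M. Wallin, H. J. Jensen, Monte Carlo calculation of the current-voltage characteristics of a two-dimensional lattice Coulomb gas, Phys. Rev. B 53 (1996).

\end{thebibliography}

\end{document}
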